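# Silting complexes over non-Dynkin preprojective algebras: a complete classification

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Lambda$ be the complete preprojective algebra of a connected non-Dynkin graph, and let $B$ be the Artin braid group of the graph. We prove that $B\times\mathbb Z$ acts simply transitively on the basic silting complexes of $\Lambda$. In particular every silting complex is tilting, which answers a question of Kimura and Mizuno. Their classification of two-term silting complexes extends from affine graphs to all non-Dynkin graphs. We also classify the spherical objects and the length hearts of the associated 2-Calabi–Yau category.

## 1. Introduction

Let $K$ be an algebraically closed field of any characteristic. Let $\Delta$ be a finite connected non-Dynkin graph without loops, with vertices $1,\dots,n$ and $m_{ij}$ edges between $i$ and $j$. Let $\Lambda$ be its complete preprojective algebra. Modules are left modules.

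The Artin group $B$ has generators $\sigma_1,\dots,\sigma_n$. The relations are $\sigma_i\sigma_j=\sigma_j\sigma_i$ if $m_{ij}=0$ and $\sigma_i\sigma_j\sigma_i=\sigma_j\sigma_i\sigma_j$ if $m_{ij}=1$. Let $B^+$ be the submonoid generated by the $\sigma_i$, and let $W$ be the Coxeter group, with generators $s_i$. With $I_i=\Lambda(1-e_i)\Lambda$, the functors $F_i=I_i\otimes^{\mathbf L}_\Lambda-$ define an action $\beta\mapsto F_\beta$ of $B$, up to isomorphism, on $\mathsf D(\operatorname{Mod}\Lambda)$.

An object $T$ of $\operatorname{per}\Lambda=\mathsf K^b(\operatorname{proj}\Lambda)$ is *silting* if it generates $\operatorname{per}\Lambda$ as a thick subcategory and $\operatorname{Hom}(T,T[q])=0$ for $q>0$. It is *tilting* if this vanishing also holds for $q<0$. The set $\operatorname{silt}\Lambda$ of isomorphism classes of basic silting complexes is ordered by $T\ge U$ if $\operatorname{Hom}(T,U[q])=0$ for all $q>0$.

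### Previous results

Iyama–Reiten [IR] and Buan–Iyama–Reiten–Scott [BIRS] constructed tilting ideals $I_w$ for $w\in W$. Kimura and Mizuno [KM, Theorem 1.1] obtained from them two disjoint families of two-term tilting complexes,
$$P_w\cong I_w,\qquad R_w=\mathbf R\mathrm{Hom}_{\Lambda^{\rm op}}(I_w,\Lambda)[1].$$
For **affine** $\Delta$ they proved that these are all the basic **two-term** silting complexes. They asked whether every silting complex is tilting for general $\Delta$. Iyama proved this for affine $\Delta$ [KM, Appendix].

In Dynkin type, Aihara–Mizuno [AM] classified the tilting complexes, and Mizuno–Yang [MY] classified the silting objects of the derived preprojective algebra. Spherical objects were classified in Dynkin type in [BDL, HW] and in type $\widetilde A$ in [IU]. Stability conditions in type $\widetilde A$, and with them the length hearts, are described in [IUU].

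Faithfulness of the braid action is known in Dynkin type [BT] and in type $\widetilde A$ [IUU]. The recent preprint [O2] proves faithfulness of a framed version over $\mathbb C$ for every Artin group. Faithfulness does not determine which objects belong to a braid group orbit.

### New results

**Theorem A.** *The map*
$$B\times\mathbb Z\longrightarrow\operatorname{silt}\Lambda,\qquad(\beta,k)\longmapsto F_\beta\Lambda[k]$$
*is a bijection. In particular, every silting complex is tilting. Moreover, $F_\beta\Lambda\ge F_\gamma\Lambda$ if and only if $\beta^{-1}\gamma\in B^+$.*

**Theorem B.** *For every connected non-Dynkin graph, the basic two-term silting complexes are exactly $\{P_w\}_{w\in W}\sqcup\{R_w\}_{w\in W}$.*

Theorem B removes the affine hypothesis from the main theorem of [KM]. Theorem A also removes the two-term hypothesis.

Let $\mathcal A$ be the category of finite-dimensional $\Lambda$-modules, with simple objects $S_1,\dots,S_n$. Let $\mathcal D\subset\mathsf D(\operatorname{Mod}\Lambda)$ consist of the complexes with finite-dimensional total cohomology. Write $X\perp Y$ if $\operatorname{Hom}(X,Y[q])=0=\operatorname{Hom}(Y,X[q])$ for all $q$.

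Call a nonzero $X\in\mathcal D$ a *semibrick* if $\operatorname{End}(X)$ is semisimple and $\operatorname{Hom}(X,X[q])=0$ for $q<0$. Call it *connected* if it is not of the form $X'\oplus X''$ with $X',X''$ nonzero and $X'\perp X''$. A *length heart* is the heart of a bounded t-structure in which every object has finite length.

**Theorem C.**

1. *Every connected semibrick has the form $F_\beta M[k]$ with $M\in\mathcal A$.*
2. *Every length heart in $\mathcal D$ equals $F_\beta\mathcal A[k]$ for a unique $(\beta,k)\in B\times\mathbb Z$.*
3. *Every spherical object of $\mathcal D$, that is, every $X$ with $\operatorname{Hom}^*(X,X)\cong K\oplus K[-2]$, is isomorphic to some $F_\beta S_i$.*

The main new content is the existence statements. To my knowledge, these were open for all wild graphs, and surjectivity in Theorem A was also open in types $\widetilde D$ and $\widetilde E$. The uniqueness of $\beta$ is an analogue of the faithfulness theorem of [O2]. We prove it directly because our category and ground field differ.

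### Method

We measure a complex by the nef part, in the sense of Zariski decomposition, of the dimension vector of its top cohomology. The negative part is supported on a Dynkin subgraph. We show that twists in this subgraph either lower the measure or split off the top cohomology.

Closely related harmonic heights occur in [O1, O2], for objects already known to lie in the braid orbit of a framing object. Those papers also use convexity of subobject dimensions and the successive simplification of lower cohomology layers. Here the descent applies to an arbitrary semibrick. No result of [O1, O2] is used. Lemma 2.2 follows Bauer's construction of Zariski decompositions [Ba], and the spectral sequence argument in Lemma 2.3 follows [IU].

## 2. Preliminaries

Identify $K_0(\mathcal D)$ with $\mathbb Z^n$ by $\alpha_i=[S_i]$, and order $\mathbb R^n$ coordinatewise. Define a symmetric form by $(\alpha_i,\alpha_i)=2$ and $(\alpha_i,\alpha_j)=-m_{ij}$ for $i\ne j$. The group $W$ acts by $s_ix=x-(x,\alpha_i)\alpha_i$.

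For a set $J$ of vertices, let $\mathbb R^J$ be the span of the $\alpha_j$ with $j\in J$. Define $W_J$, $B_J$ and $B_J^+$ using the generators indexed by $J$. Call $J$ *Dynkin* if the form on $\mathbb R^J$ is positive definite, or equivalently if $W_J$ is finite. Such a set may be empty or disconnected.

For $w\in W$, let $\sigma_w\in B^+$ be the lift of a reduced expression, and put $F_w=F_{\sigma_w}$.

The ring $\Lambda$ is infinite-dimensional and semiperfect, and $\operatorname{per}\Lambda$ is Krull–Schmidt [KM, §§2, 4]. We use the following standard facts from [BIRS, §III.1], with sections numbered as in [KM].

**(F1)** There is a projective resolution
$$0\to\Lambda e_i\to\bigoplus_j(\Lambda e_j)^{m_{ij}}\to\Lambda e_i\to S_i\to0,$$
whose maps are given, up to sign, by the arrows at $i$. The same holds for right modules. In particular $\mathcal D\subset\operatorname{per}\Lambda$.

**(F2)** For $Y,Z\in\mathcal A$ we have $\operatorname{Ext}^q(Y,Z)\cong\operatorname{Ext}^{2-q}(Z,Y)^*$. Together with (F1), this gives
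$$([Y],[Z])=\dim\operatorname{Hom}(Y,Z)+\dim\operatorname{Hom}(Z,Y)-\dim\operatorname{Ext}^1(Y,Z).\tag{1}$$

**(F3)** If $w=s_{i_1}\cdots s_{i_r}$ is reduced, then $I_w=I_{i_1}\cdots I_{i_r}\cong I_{i_1}\otimes^{\mathbf L}\cdots\otimes^{\mathbf L}I_{i_r}$. On each side, $I_w$ is a tilting module of projective dimension at most one, whose endomorphisms are the multiplications by $\Lambda$ on the other side. Thus $F_w=I_w\otimes^{\mathbf L}-$ and $F_w^{-1}=\mathbf R\mathrm{Hom}(I_w,-)$.

We write $\mathcal D^{[a,m]}$, $\mathcal D^{\le m}$, $\tau_{<m}$ and so on for the standard t-structure. Call $Y\in\mathcal A$ *$J$-free* if $\operatorname{Hom}(S_j,Y)=0$ for all $j\in J$.

**Lemma 2.1.** *Let $J$ be any set of vertices, $w\in W_J$ and $Y\in\mathcal A$.*

(a) *The functors $F_\beta$ preserve $\operatorname{per}\Lambda$ and $\mathcal D$. The module $H^q(F_\beta\Lambda)$ is infinite-dimensional exactly when $q=0$. For $\beta\in B_J$ and $X\in\mathcal D$, we have $[H^qF_\beta X]-[H^qX]\in\mathbb R^J$ for all $q$.*

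(b) *We have $F_iS_i\cong S_i[1]$, and $F_i$ acts on $K_0(\mathcal D)$ as $s_i$. If $X\perp S_i$, then $F_i^{-1}X\cong X$.*

(c) *We have $F_wY\in\mathcal D^{[-1,0]}$. If $Y$ is $J$-free, then $F_wY\in\mathcal A$.*

(d) *We have $F_w^{-1}Y\in\mathcal D^{[0,1]}$. For $X\in\mathcal D^{\le m}$, we have $F_j^{-1}X\in\mathcal D^{\le m}$ if and only if $\operatorname{Hom}(H^mX,S_j)=0$. If this holds for all $j\in J$, then $F_w^{-1}X\in\mathcal D^{\le m}$.*

*Proof.* Equivalences preserve compact objects, hence preserve $\operatorname{per}\Lambda$. For perfect $X$, the third term of the triangle
$$F_iX\to X\to(\Lambda/I_i)\otimes^{\mathbf L}X\to$$
is a finite sum of shifts of $S_i$. Applying this to $X$ and to $F_i^{-1}X$ gives (a). Taking $X=S_j$ and using (F1) gives the first two claims of (b). The last claim of (b) follows from the triangle $\mathbf R\mathrm{Hom}(\Lambda/I_i,X)\to X\to F_i^{-1}X\to$.

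The first triangle also shows that $\Lambda/I_w$ has finite length, with composition factors indexed by $J$. By symmetry this holds on both sides. By (F1), $\operatorname{Tor}_2(\Lambda/I_j,Y)\cong\operatorname{Hom}(S_j,Y)$. So for $J$-free $Y$ we have $\operatorname{Tor}_1(I_w,Y)=\operatorname{Tor}_2(\Lambda/I_w,Y)=0$. With (F3), this proves (c).

Finally, (d) follows from (F3) and
$$H^{m+1}F_w^{-1}X\cong\operatorname{Ext}^1(I_w,H^mX)\cong\operatorname{Ext}^2(\Lambda/I_w,H^mX)\cong\operatorname{Hom}(H^mX,\Lambda/I_w)^*.\qquad\square$$

Call $p\in\mathbb R^n_{\ge0}$ *nef* if $(p,\alpha_i)\le0$ for all $i$. Put $|p|=\sum_i p_i$.

**Lemma 2.2.** *For $d\in\mathbb Z^n_{\ge0}$ there is a greatest nef vector $p=p(d)$ with $p\le d$. Let $J(d)$ be the support of $d-p$.*

(a) *The set $J(d)$ is Dynkin, and $(p,\alpha_j)=0$ for $j\in J(d)$.*

(b) *There is an integer $N>0$, depending only on $\Delta$, with $Np\in\mathbb Z^n$.*

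(c) *Let $L\supseteq J(d)$ be Dynkin, with $(p,\alpha_j)=0$ for all $j\in L$. If $d'\in\mathbb Z^n_{\ge0}$ agrees with $d$ outside $L$, then $p(d')\le p$. Equality holds if and only if $d'\ge p$.*

*Proof.* The nef condition reads $2p_i\le\sum_jm_{ij}p_j$. The nef vectors below $d$ therefore form a nonempty compact set closed under coordinatewise maximum. An element maximizing $|p|$ is the greatest one.

(a) If $j\in J(d)$ and $(p,\alpha_j)<0$, then $p+\varepsilon\alpha_j$ contradicts maximality for small $\varepsilon>0$. If $J(d)$ is not Dynkin, its adjacency matrix has an eigenvector $v\ge0$ with eigenvalue at least $2$, by Perron–Frobenius. Extended by zero, $v$ is nef. Then $p+\varepsilon v$ contradicts maximality.

(b) The coordinates of $p$ outside $J(d)$ are integers. By (a), the others solve an integral linear system whose matrix is the Cartan matrix of $J(d)$. Take $N$ to be the product of the Cartan determinants of all Dynkin subsets.

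(c) Write $p(d')-p=u-v$, where $u,v\ge0$ have disjoint supports. Outside $L$ we have $p(d')_i\le d'_i=p_i$, so $u\in\mathbb R^L$. Hence
$$(u,u)=(p(d'),u)-(p,u)+(v,u)\le0,$$
and so $u=0$. The criterion for equality follows from the definition of $p(d')$. $\square$

**Lemma 2.3.** *Let $X\in\mathcal D^{\le m}$ be a semibrick, let $M=H^mX$, and let $l<m$.*

(a) *We have $\operatorname{Ext}^1(M,H^lX)=0$.*

(b) *If $\operatorname{Ext}^2(M,H^{l-1}X)=0$, then $\operatorname{Hom}(M,H^lX)=0$.*

*Proof.* (a) Consider the standard spectral sequence
$$E_2^{r,q}=\bigoplus_k\operatorname{Ext}^r(H^kX,H^{k+q}X)\ \Longrightarrow\ \operatorname{Hom}(X,X[r+q]).$$
It is concentrated in $0\le r\le2$, so $E_2^{1,q}=E_\infty^{1,q}$. This term vanishes for $q\le-2$, since $X$ has no negative self-extensions.

For $q=-1$, it is a quotient of the ideal of endomorphisms of $X$ that vanish on cohomology. For each $f$ in this ideal, $1+f$ is invertible. The ideal therefore lies in the radical of $\operatorname{End}(X)$, which is zero. Now take $q=l-m$.

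(b) Let $f:M\to H^lX$. The obstruction to lifting $f[-l]$ to $\tau_{\le l}X$ lies in $\operatorname{Hom}(M[-l],(\tau_{<l}X)[1])$. This group vanishes because $\operatorname{Ext}^{1+l-k}(M,H^kX)=0$ for every $k<l$. A lift yields a composite $X\to M[-m]\to X[l-m]$ that induces $f$ on $H^m$. This composite is zero because $l<m$. Hence $f=0$. $\square$

## 3. Descent

**Proposition 3.1.** *Let $X\in\mathcal D^{[a,m]}$ be a connected semibrick. Put $d=[H^mX]$, $p=p(d)$ and $J=J(d)$. There is $\beta\in B_J$ such that $X'=F_\beta X$ lies in $\mathcal D^{[a,m]}$ and satisfies one of the following:*

(i) $X'\in\mathcal A[-m]$;

(ii) $H^mX'=0$;

(iii) $[H^mX']\not\ge p$, *and hence* $|p([H^mX'])|<|p|$.

*Proof.* The implication in (iii) follows from Lemmas 2.1(a) and 2.2(c). Assume that (ii) and (iii) never occur.

For each $X'\in\mathcal D^{[a,m]}$ in the $B_J$-orbit of $X$, the vector
$$\nu(X')=[H^mX']-p$$
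is then nonnegative and supported in $J$. Choose such an object for which the support $L$ of $\nu$ is minimal. Let $\mathcal C$ be the intersection of its $B_L$-orbit with $\mathcal D^{[a,m]}$. By Lemma 2.1(a) and minimality,
$$\nu(X')\ge0\text{ has support exactly }L\quad\text{for every }X'\in\mathcal C.\tag{2}$$

From now on $X$ denotes an arbitrary member of $\mathcal C$, and $M=H^mX$. Let $l(X)$ be the least $k<m$ for which $H^kX$ is not $L$-free. Put $l(X)=m$ if there is no such $k$.

**Step 1.** *If $k<l(X)$ and $Y=H^kX$, then $([Y],\alpha_j)=0$ for all $j\in L$, and $M\perp Y$.*

We may assume $k\ge a$. Both $Y$ and $H^aX$ are then $L$-free. Since $W_L$ is finite, we can choose $w\in W_L$ with
$$(w[Y],\alpha_j)\le0\quad\text{for all }j\in L.$$
By Lemma 2.1(c), $Y'=F_wY$ is a module and $F_wX\in\mathcal C$. The top cohomology of $F_wX$ is $M'=I_w\otimes M$.

Put $Z=\operatorname{Tor}_1(I_w,M)$. The triangle $Z[1]\to F_wM\to M'\to Z[2]$ gives an exact sequence
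$$0=\operatorname{Hom}(Z[2],Y'[1])\to\operatorname{Ext}^1(M',Y')\to\operatorname{Hom}(F_wM,F_wY[1]).$$
The last term is $\operatorname{Ext}^1(M,Y)$, which is zero by Lemma 2.3(a). So (1) gives
$$0\le([M'],[Y'])=(p,[Y'])+(\nu(F_wX),w[Y]).$$

The first summand is nonpositive because $p$ is nef. The second is nonpositive by the choice of $w$. Both therefore vanish, and (2) forces $(w[Y],\alpha_j)=0$ for all $j\in L$. Thus $W_L$ fixes $w[Y]$, so $w[Y]=[Y]$. This proves the first claim.

It follows that $([M],[Y])=(p,[Y])=0$. Since $\operatorname{Ext}^1(M,Y)=0$, formula (1) and (F2) give $M\perp Y$.

**Step 2.** *Suppose $l=l(X)<m$, and choose $j\in L$ with $\operatorname{Hom}(S_j,H^lX)\ne0$. Then $X'=F_j^{-1}X$ belongs to $\mathcal C$, and*
$$\tau_{<l}X'\cong\tau_{<l}X,\qquad\tau_{\ge l}X'\cong F_j^{-1}\tau_{\ge l}X.\tag{3}$$

Step 1 gives $M\perp H^{l-1}X$. By Lemma 2.3(b), $\operatorname{Hom}(M,H^lX)=0$, and hence $\operatorname{Hom}(M,S_j)=0$. Lemma 2.1(d) shows that $X'\in\mathcal C$.

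We claim that $H^kX\perp S_j$ for all $k<l$. Otherwise, let $k<l$ be the least exception and put $Y=H^kX$. We have $\operatorname{Hom}(S_j,Y)=0$, and $([Y],\alpha_j)=0$ by Step 1. Therefore
$$e:=\dim\operatorname{Ext}^1(S_j,Y)=\dim\operatorname{Ext}^2(S_j,Y)>0.$$

The functor $F_j^{-1}$ fixes $\tau_{<k}X$ and preserves $\mathcal D^{\ge k}$. So $X'$ and $X$ have the same cohomology below degree $k$, and $H^kX'=Y':=\operatorname{Hom}(I_j,Y)$. Applying $\operatorname{Hom}(-,Y)$ to $0\to I_j\to\Lambda\to\Lambda/I_j\to0$ gives an exact sequence
$$0\to Y\to Y'\to S_j^{\,e}\to0.$$

For $i\in L$, the module $I_j\otimes S_i$ is supported in $L$. Hence $\operatorname{Hom}(S_i,Y')=\operatorname{Hom}(I_j\otimes S_i,Y)=0$. So $Y'$ is $L$-free and $k<l(X')$. Step 1, applied to $X'$, gives $0=([Y'],\alpha_j)=2e$, a contradiction.

This proves the claim. Consequently $F_j^{-1}$ fixes $\tau_{<l}X$. It also preserves $\mathcal D^{\ge l}$, and (3) follows.

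**Step 3.** *Some $X\in\mathcal C$ has $l(X)=m$.*

Choose $X\in\mathcal C$ with $l=l(X)$ maximal, and suppose $l<m$. By (3) and maximality, Step 2 leaves $l$ unchanged. We can therefore repeat it indefinitely, using vertices $j_1,j_2,\ldots\in L$.

Suppose that the word $w=s_{j_1}\cdots s_{j_r}$ is reduced, and put $j=j_{r+1}$. The object reached after $r$ steps is $F_w^{-1}X$. By (3),
$$0\ne\operatorname{Hom}(S_j,H^lF_w^{-1}X)=\operatorname{Hom}(F_wS_j[-l],\tau_{\ge l}X).$$
If $\ell(ws_j)<\ell(w)$, then $F_wS_j\cong F_{ws_j}S_j[1]\in\mathcal D^{\le-1}$, and the right side vanishes. Hence $s_{j_1}\cdots s_{j_{r+1}}$ is reduced too. This produces arbitrarily long reduced words in the finite group $W_L$, a contradiction.

Finally, take $X\in\mathcal C$ with $l(X)=m$. By Step 1, $M\perp\tau_{<m}X$. So $X\cong\tau_{<m}X\oplus M[-m]$ with orthogonal summands. We have $M\ne0$ because (ii) does not occur. Since $X$ is connected, (i) holds. $\square$

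## 4. The existence statements

### Proof of Theorem C(1)

Choose a shortest interval $[a,m]$ such that $\mathcal D^{[a,m]}$ meets the $B$-orbit of the given semibrick. In this intersection, choose $X$ with $|p([H^mX])|$ minimal. This is possible by Lemma 2.2(b). These choices exclude alternatives (ii) and (iii) of Proposition 3.1, so (i) holds. $\square$

### Existence in Theorem C(2)

Let $\mathcal H$ be a length heart. The classes of its simple objects form a basis of $K_0(\mathcal D)$, so there are $n$ of them. Their direct sum $X$ is a semibrick that generates $\mathcal D$.

Suppose $X=X'\oplus X''$ with $X'\perp X''$. Then $\mathcal D$ is the orthogonal direct sum of the thick subcategories generated by $X'$ and $X''$. Each $S_i$ lies in one of the two. Adjacent simples lie in the same one, because they have a nonzero extension group. Since $\Delta$ is connected, $X'$ or $X''$ is zero. So $X$ is connected.

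By C(1), $X\in F_\beta\mathcal A[k]$ for some $(\beta,k)$. Hence $\mathcal H\subseteq F_\beta\mathcal A[k]$. Nested hearts of bounded t-structures are equal. $\square$

### Proof of Theorem C(3)

A spherical object is a connected semibrick. By C(1), its $B\times\mathbb Z$-orbit contains a module. Choose one, $M$, of least dimension. We finish with the usual reflection argument (compare [DST]).

Since $([M],[M])=2$, some $i$ has $([M],\alpha_i)>0$. If $\operatorname{Hom}(S_i,M)=0$, then $F_iM$ is a module. If $\operatorname{Hom}(M,S_i)=0$, then $F_i^{-1}M$ is a module. Either would have the smaller dimension vector $s_i[M]$.

So there is a nonzero composite $M\twoheadrightarrow S_i\hookrightarrow M$. It is invertible, so $M\cong S_i$. Shifts are absorbed by $F_iS_i\cong S_i[1]$. $\square$

### Surjectivity in Theorem A

For a silting complex $T$, put
$$\mathcal A_T=\{X\in\mathcal D:\operatorname{Hom}(T,X[q])=0\text{ for all }q\ne0\}.$$
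Then $\mathcal A_\Lambda=\mathcal A$, and $T\mapsto\mathcal A_T$ commutes with the action of $B\times\mathbb Z$.

**Lemma 4.1.** *The category $\mathcal A_T$ is a length heart in $\mathcal D$. If $T$ is basic and $\mathcal A_T=F_\beta\mathcal A[k]$, then $T\cong F_\beta\Lambda[k]$.*

*Proof.* The object $T$ is a compact generator of $\mathsf D(\operatorname{Mod}\Lambda)$ without positive self-extensions. By [HKM, Theorem 1.3], the vanishing of $\operatorname{Hom}(T,X[q])$ for $q>0$, respectively for $q<0$, defines a t-structure. The same theorem says that $\operatorname{Hom}(T,-)$ identifies its heart with the category of right $\operatorname{End}(T)$-modules.

Since $T$ and $\Lambda$ generate the same thick subcategory, $X$ lies in $\mathcal D$ if and only if $\bigoplus_q\operatorname{Hom}(T,X[q])$ is finite-dimensional. The t-structure therefore restricts to a bounded one on $\mathcal D$. Its heart $\mathcal A_T$ is equivalent to the category of finite-dimensional right $\operatorname{End}(T)$-modules, which is a length category.

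For the second claim we may assume $\mathcal A_T=\mathcal A$. Represent $T$ by a complex of projectives with radical differentials. Then
$$\operatorname{Hom}(T^{-q},S_i)=\operatorname{Hom}(T,S_i[q])=0$$
for all $i$ and all $q\ne0$. So $T$ is a projective module. It is a basic generator, hence $T\cong\Lambda$. $\square$

Lemma 4.1 and the existence part of C(2) show that every basic silting complex is some $F_\beta\Lambda[k]$. It is tilting because $\Lambda$ is. $\square$

### Proof of Theorem B

The complexes $P_w$ and $R_w$ are two-term by (F3). We have $P_w\cong F_w\Lambda$. Also
$$I_w\otimes^{\mathbf L}\mathbf R\mathrm{Hom}_{\Lambda^{\rm op}}(I_w,\Lambda)\cong\mathbf R\mathrm{Hom}_{\Lambda^{\rm op}}(I_w,I_w)\cong\Lambda,$$
so $R_w\cong F_w^{-1}\Lambda[1]$. Both families thus consist of basic tilting complexes. They are disjoint by Lemma 2.1(a).

Let $T=F_\beta\Lambda[k]$ be two-term. Lemma 2.1(a) gives $k\in\{0,1\}$. Let $w$ be the image of $\beta$ in $W$. Put $U=P_w$ if $k=0$, and $U=R_{w^{-1}}$ if $k=1$.

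The simple objects of both $\mathcal A_T$ and $\mathcal A_U$ have classes $(-1)^kw\alpha_i$. Let $\theta$ be the linear form taking the value $1$ on each of these classes. It is positive on all nonzero objects of both hearts.

Since $T$ is two-term, $\operatorname{Hom}(T,Y[q])=0$ for $Y\in\mathcal A$ and $q\ne0,1$. The aisle of its t-structure therefore lies between $\mathcal D^{\le-1}$ and $\mathcal D^{\le0}$. Any such t-structure is a tilt of the standard one [Po, Lemma 1.1.2]. In this case the torsion pair is
$$(\mathcal T_T,\mathcal F_T)=(\mathcal A\cap\mathcal A_T,\ \mathcal A\cap\mathcal A_T[-1]).$$
The same holds for $U$.

The form $\theta$ is positive on nonzero objects of $\mathcal T_T$ and negative on nonzero objects of $\mathcal F_U$. The image of a map from $\mathcal T_T$ to $\mathcal F_U$ lies in both classes, so it is zero. Hence $\mathcal T_T\subseteq\mathcal T_U$, and equality holds by symmetry. Thus $\mathcal A_T=\mathcal A_U$, and $T\cong U$ by Lemma 4.1. $\square$

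## 5. Uniqueness and the partial order

Regard $B$ as a graph, with an edge between $g$ and $\sigma_ig$ for all $g$ and $i$. Subsets carry the induced graph structure. Put $S=\bigoplus_iS_i$ and
$$\Omega_m=\{g\in B:F_gS\in\mathcal D^{\le m}\}.$$
These sets increase with $m$ and exhaust $B$. They satisfy $B^+\Omega_m\subseteq\Omega_m$. We shall prove that $\Omega_0=B^+$.

We use two facts about the Artin monoid of a Dynkin set $J$ [BS]. Any two elements $a,b$ have a least common right multiple $a\vee b$. Every element of $B_J$ has the form $a^{-1}b$ with $a,b\in B_J^+$.

In the next three lemmas $m\ge1$ is fixed, and $d(g)=[H^mF_gS]$ for $g\in\Omega_m$.

**Lemma 5.1.** *Let $J$ be Dynkin and let $g_1,g_2\in\Omega_m\cap B_Jh$. There is $g_0\in\Omega_m$ with $g_1,g_2\in B_J^+g_0$.*

*Proof.* Write $g=ag_1=bg_2$ with $a,b\in B_J^+$. It suffices to prove, for all $g,a,b$, that
$$a^{-1}g,\ b^{-1}g\in\Omega_m\quad\Longrightarrow\quad(a\vee b)^{-1}g\in\Omega_m.$$
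We use induction on the length of $a\vee b$. The cases $a=1$ and $b=1$ are trivial. If $a$ and $b$ have a common left divisor $\sigma_i$, cancel it from $a$, $b$ and $g$, and apply induction.

Otherwise choose left divisors $\sigma_i$ of $a$ and $\sigma_j$ of $b$. Then $g$, $\sigma_i^{-1}g$ and $\sigma_j^{-1}g$ lie in $\Omega_m$. The element $c=\sigma_i\vee\sigma_j$ is the lift of the longest element of $W_{\{i,j\}}$. So $c^{-1}g\in\Omega_m$ by Lemma 2.1(d).

Apply the common-divisor case first to $(a,c)$ and then to $(a\vee c,b)$. Both least common multiples divide $a\vee b$, and the second equals it. $\square$

**Lemma 5.2.** *Let $J$ be Dynkin and $h\in\Omega_m$. Let $p\in d(h)+\mathbb R^J$ satisfy $(p,\alpha_j)=0$ for all $j\in J$. Then*
$$A=\{g\in\Omega_m\cap B_Jh:\ d(g)\not\ge p\}$$
*is empty or connected.*

*Proof.* For $g\in\Omega_m\cap B_Jh$, put $A(g)=A\cap\{\sigma_wg:w\in W_J\}$.

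*Claim 1: $A(g)$ is empty or connected.*

Let $M=H^mF_gS$. Define a continuous convex function on $(\mathbb R^J)^*$ by
$$f(\theta)=\max_Q\ \theta([Q]-p),$$
where $Q$ runs through the quotients of $M$ by submodules supported in $J$. For such $Q$ and $w\in W_J$,
$$w[Q]=[F_wQ]\le[I_w\otimes Q]\le[I_w\otimes M]=d(\sigma_wg).$$

Equality holds for some $Q$. To see this, apply $F_w^{-1}$ to the triangle $\operatorname{Tor}_1(I_w,M)[1]\to F_wM\to I_w\otimes M\to$. We get a triangle $Z\to M\to Q\to$ with $Z\in\mathcal D^{[-1,0]}$ and $Q\in\mathcal D^{[0,1]}$. Its cohomology sequence shows that $Z$ and $Q$ are modules. Moreover $w[Q]=d(\sigma_wg)$, so $[Z]\in\mathbb R^J$.

Since $wp=p$, it follows that
$$f(\varphi\circ w)=\varphi(d(\sigma_wg)-p)$$
whenever $\varphi(\alpha_j)\ge0$ for all $j\in J$. As $\varphi$ varies, the forms $\varphi\circ w$ fill a closed Weyl chamber $C_w$. Thus $\sigma_wg\in A$ exactly when $C_w$ meets the open convex set $\{f<0\}$.

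A generic segment in this set joins any two such chambers by a gallery of such chambers. Adjacent chambers $C_w,C_{s_jw}$ correspond to adjacent vertices of $B$. This proves Claim 1.

*Claim 2: if $A(g)\ne\emptyset$, $j\in J$ and $\sigma_j^{-1}g\in\Omega_m$, then $A(g)$ meets $A(\sigma_j^{-1}g)$.*

By Lemma 2.1(d), $\operatorname{Hom}(M,S_j)=0$. For $Q$ as above, put $s=\dim\operatorname{Hom}(S_j,Q)$. Formula (1) gives $([Q],\alpha_j)\le s$. If $\theta(\alpha_j)<0$, then
$$\theta\bigl(s_j([Q]-p)\bigr)\le\theta([Q]-s\alpha_j-p)=\theta([Q/S_j^{\,s}]-p)\le f(\theta).$$
So $f(\theta\circ s_j)\le f(\theta)$ for such $\theta$.

The nonempty open set $\{f<0\}$ therefore contains a form $\theta$ with $\theta(\alpha_j)>0$ lying in the interior of some $C_w$. Then $w\alpha_j$ is a positive root, so $\sigma_{ws_j}=\sigma_w\sigma_j$. The element $\sigma_wg=\sigma_{ws_j}\sigma_j^{-1}g$ lies in both sets. This proves Claim 2.

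Now let $g_1,g_2\in A$, and take $g_0$ from Lemma 5.1. We have $g_1\in A(g_1)$. Pass from $g_1$ to $g_0$ by removing one positive generator at a time. This path stays in $\Omega_m\cap B_Jh$. The two claims show that $g_1$ is joined within $A$ to the connected set $A(g_0)$. The same holds for $g_2$. $\square$

**Lemma 5.3.** *If two elements of $\Omega_{m-1}$ are joined by a path in $\Omega_m$, then they are joined by a path in $\Omega_{m-1}$.*

*Proof.* Define the *height* of $g\in\Omega_m$ to be $-1$ if $d(g)=0$, and $|p(d(g))|$ otherwise. By Lemma 2.2(b), we can choose a path between the two elements whose maximal height $t$ is least. Suppose $t\ge0$, and let $\Omega^{<t}\subset\Omega_m$ be the set of vertices of height less than $t$.

Let $h$ have height $t$. Write $d=d(h)$, $p=p(d)$ and $J=J(d)$. For a Dynkin set $L\supseteq J$ with $(p,\alpha_j)=0$ for all $j\in L$, put
$$A_L(h)=\Omega^{<t}\cap B_Lh.$$

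*This set is nonempty.* Apply Proposition 3.1 to the connected semibrick $F_hS$. Alternative (i) would give $F_g\mathcal A=\mathcal A[-m]$ for some $g$. Then $F_g\Lambda\cong\Lambda[-m]$ by Lemma 4.1, contradicting Lemma 2.1(a). Alternatives (ii) and (iii) each give an element of $A_J(h)\subseteq A_L(h)$.

*This set is connected.* If $p\ne0$, this follows from Lemmas 2.2(c) and 5.2. If $p=0$, then $A_L(h)=\Omega_{m-1}\cap B_Lh$. This set is stable under $B_L^+$, and any two of its elements satisfy $ag_1=bg_2$ for some $a,b\in B_L^+$. So it is connected.

Let $E(h)$ be the component of $\Omega^{<t}$ containing $A_J(h)$. It contains all the sets $A_L(h)$. We claim that for each neighbour $h'\in\Omega_m$ of $h$,
$$h'\in E(h)\ \text{ if $h'$ has height}<t,\qquad E(h')=E(h)\ \text{ if $h'$ has height }t.\tag{4}$$

Let $h'=\sigma_i^{\pm1}h$ have height at most $t$, and write $d'=d(h')=d+x\alpha_i$. For any $M\in\mathcal A$, the module $\operatorname{Tor}_1(I_i,M)$ is supported at $i$. Hence $[I_i\otimes M]=s_i[M]+s\alpha_i$ for some $s\ge0$. For either sign in $h'=\sigma_i^{\pm1}h$, this gives $(d+d',\alpha_i)\ge0$, that is,
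$$x\ge-(d,\alpha_i).\tag{5}$$

*Case $i\in J$.* If $h'$ has height less than $t$, then $h'\in A_J(h)$. Otherwise Lemma 2.2(c) gives $p(d')=p$ and $J(d')\subseteq J$. Then $A_{J(d')}(h')\subseteq A_J(h)$, so $E(h')=E(h)$.

*Case $i\notin J$.* Both terms of $(d,\alpha_i)=(p,\alpha_i)+(d-p,\alpha_i)$ are nonpositive. By (5), $x\ge0$, so $d'\ge d$. Therefore $h'$ has height $t$ and $p(d')=p$.

If $x>0$, then $i\in J(d')$, and the first case applies with $h$ and $h'$ exchanged. If $x=0$, then (5) forces $(p,\alpha_i)=0=(d-p,\alpha_i)$. So $i$ has no neighbour in $J$, and $L=J\cup\{i\}$ is Dynkin. The set $A_L(h)=A_L(h')$ lies in both $E(h)$ and $E(h')$. This proves (4).

Consider a maximal run of vertices of height $t$ in our path. By (4), the vertices immediately before and after the run lie in the same component of $\Omega^{<t}$. Replacing every such run by a path in $\Omega^{<t}$ contradicts the minimality of $t$. Thus $t=-1$, and the path lies in $\Omega_{m-1}$. $\square$

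**Proposition 5.4.** *We have $\Omega_0=B^+$.*

*Proof.* Clearly $B^+\subseteq\Omega_0$. Every path in $B$ lies in some $\Omega_m$, so $\Omega_0$ is connected by Lemma 5.3. It therefore suffices to show that
$$g\in B^+,\quad\sigma_i^{-1}g\in\Omega_0\quad\Longrightarrow\quad\sigma_i^{-1}g\in B^+.$$

We use induction on $\deg g$, where $\deg:B\to\mathbb Z$ sends each generator to $1$. The case $g=1$ does not occur, since $F_i^{-1}S_i\cong S_i[-1]$. Write $g=\sigma_jg'$ with $g'\in B^+$. We may assume $j\ne i$.

Both $\sigma_i^{-1}g$ and $\sigma_j^{-1}g$ lie in $\Omega_0$. By Lemma 2.1(d), $\sigma_u^{-1}g\in\Omega_0$ for every reduced alternating word $u=s_js_is_j\cdots$. Starting from $g'$ and applying induction repeatedly, all these elements lie in $B^+$.

Their degrees are nonnegative, so $W_{\{i,j\}}$ is finite. Take $u$ to be its longest element. Then $\sigma_i$ left-divides $\sigma_u$, and
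$$\sigma_i^{-1}g=(\sigma_i^{-1}\sigma_u)(\sigma_u^{-1}g)\in B^+.\qquad\square$$

### End of the proofs of Theorems A and C

The inequality $\Lambda\ge F_g\Lambda$ says that $F_g\Lambda$ has no cohomology in positive degrees. This holds for $g\in B^+$. Conversely, it implies $F_gS\in\mathcal D^{\le0}$ by (F1), and so $g\in B^+$ by Proposition 5.4. This proves the statement about the order.

Suppose $F_g\Lambda[k]\cong\Lambda$. Lemma 2.1(a) gives $k=0$. Both $g$ and $g^{-1}$ then lie in $B^+$. Hence $\deg g=0$ and $g=1$. This proves injectivity in Theorem A. Uniqueness in C(2) follows by Lemma 4.1. $\square$
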